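# Long-range competition in the linear regime: how many infections coexist, and when a variant survives

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study competing SI infections in dimension $d\ge2$, in which an infected individual at $x$ infects a susceptible individual at $y$ at a rate decaying like $|x-y|^{-\alpha}$. We take $\alpha>2d+1$, so that the epidemic advances as a front. For a Poisson population and $\alpha\le(5d+3)/2$ we determine two critical exponents. First, if every individual in a ball of radius $R$ carries its own infection and all rates are equal, then $R^{\theta+o(1)}$ infections coexist forever, where $\theta=(d-1)(\alpha-2d-1)/(2\alpha-3d-1)$. Second, a variant that appears at a flat front and is $\lambda$ times as contagious as the resident has survival probability $(\lambda-1)^{\zeta+o(1)}$ as $\lambda\downarrow1$, after integrating over its depth, where $\zeta=(d-1)(\alpha-d)/(2(\alpha-2d-1))$. On $\mathbb Z^d$ we prove that infections are lost at a polynomial rate for every $\alpha>2d+1$, and that there are no bi-infinite geodesics, in any dimension, when $2d+1<\alpha<2d+2$. The main idea is that every long line of descent is forced to use a long edge, so that lines of descent can be counted by counting edges.

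## 1. Introduction

Picture an epidemic that moves through a population along a front, while mutations keep producing new strains. Most strains are soon cut off from the susceptible individuals by their neighbours. How many of them persist? And if one strain is slightly more contagious than the others, how likely is it to establish itself?

Lodewijks and Maitra [21] introduced a model of competing infections with long-range transmission, based on the long-range first-passage percolation (FPP) of Chatterjee and Dey [8]. They determined when two infections coexist on a large torus if $\alpha<d$. In that regime space plays almost no role, and the infections behave like branching processes.

Here we consider the opposite regime $\alpha>2d+1$, in which growth is linear [8] and the outcome is decided by the random geometry of the front. The answers to both questions are then expected to be power laws, with exponents fixed by the fluctuations of the front [15]. We know of no undirected FPP model with independent edge times in which either power law has been established. We prove both for a Poisson population and an interval of values of $\alpha$, in every dimension $d\ge 2$.

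### 1.1. Model definition

Fix $d\ge2$ and $\alpha>2d+1$. The *population* $V$ is either $\mathbb Z^d$ or a Poisson process of unit intensity in $\mathbb R^d$. Every pair $e=\{x,y\}\subset V$ is an edge. We write $|e|=|x-y|$ for its Euclidean length and $\langle e\rangle=\max\{1,|e|\}$. Given $V$, the edges have independent exponential times $\tau_e$ of rate $\langle e\rangle^{-\alpha}$.

Paths are self-avoiding, and $\tau(\pi)=\sum_{e\in\pi}\tau_e$. Let $T(x,y)$ be the least time of a path from $x$ to $y$, and $T_\ell(x,y)$ the least time of such a path whose edges have length at most $\ell$. Points of $\mathbb R^d$ are replaced by their nearest vertices. For $H\subset\mathbb R^d$ we set $T(H,y)=\min_{x\in V\cap H}T(x,y)$, and likewise for $T_\ell$.

The expected number of $k$-step paths from a given vertex with time at most $t$ is at most $(Ct)^k/k!$. So there are finitely many paths of bounded time from each vertex, and optimal paths, called *geodesics*, exist. They are almost surely unique. A *bigeodesic* is a bi-infinite path all of whose finite sub-paths are geodesics.

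In the competition process, an infection of intensity $\lambda$ crosses the edge $e$ in time $\tau_e/\lambda$, and each vertex keeps the first infection that reaches it. By memorylessness, this is the Markov process in which an infected vertex infects a susceptible one along $e$ at rate $\lambda\langle e\rangle^{-\alpha}$. An infection *survives* if it reaches infinitely many vertices. We use two initial conditions.

* **Many neutral infections.** Every vertex in the ball $B_R=\{|x|\le R\}$ starts with its own infection of intensity $1$. We let $N_R$ be the number of infections that survive.
* **One variant.** Let $\mathbf e$ be the first basis vector and $\mathbb H=\{x\cdot\mathbf e\le0\}$. One vertex $x\in V\cap\mathbb H$ carries an infection $\oplus$ of intensity $\lambda>1$. All other vertices in $\mathbb H$ carry an infection $\ominus$ of intensity $1$. We call $x$ *successful* if $\oplus$ survives, and let $U(\lambda)$ be the expected number of successful vertices per unit area of $\partial\mathbb H$.

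For a Poisson population, the Mecke formula shows that $U(\lambda)$ is the survival probability of a variant placed at $-h\mathbf e$, integrated over $h>0$.

**Notation.** We set
$$b=\alpha-2d-1,\qquad \beta=d+b,\qquad \chi=\frac{d+1}{d+1+2b},\qquad \xi=\frac{1+\chi}{2}.$$
These satisfy
$$\beta\chi=1+(d-1)\xi,\qquad\text{equivalently}\qquad (\ell^{1/\chi})^{\frac{d+1}2}\,\ell^{\frac{d-1}2}=\ell^{\beta}.\tag{1.1}$$
Throughout, $n$ is a large parameter. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(n^{-A})$ for every $A$. We write $X\prec Y$, or $X=O_\prec(Y)$, if for every $\varepsilon>0$ we have $|X|\le n^\varepsilon Y$ w.o.p. Such a bound for a family of points or paths holds for all its members simultaneously. Replacing $n$ by a fixed power of $n$ does not change these notions. A *scale* is a deterministic number in $[n^\delta,n^{1-\delta}]$ for some fixed $\delta>0$, and all bounds are uniform over this interval. Constants $c,C$ may change from line to line.

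### 1.2. Statements of main results

The exact exponents are obtained under the following assumption.

**Assumption 1.1.** The population is Poisson and $2d+1<\alpha\le(5d+3)/2$. Equivalently, $V$ is Poisson and $\chi\in[1/2,1)$.

**Theorem 1.2 (Number of coexisting infections).** *Under Assumption 1.1, as $R\to\infty$,*
$$\frac{\log N_R}{\log R}\ \overset{\mathbb P}{\longrightarrow}\ \theta:=(d-1)(1-\xi)=\frac{(d-1)(\alpha-2d-1)}{2\alpha-3d-1}.$$

**Theorem 1.3 (Survival of a variant).** *Under Assumption 1.1,*
$$\lim_{\lambda\downarrow1}\frac{\log U(\lambda)}{\log(\lambda-1)}=\zeta:=\frac{(d-1)\xi}{1-\chi}=\frac{(d-1)(\alpha-d)}{2(\alpha-2d-1)}.$$

The next result also holds on the lattice, and needs no information about the limit shape.

**Theorem 1.4 (Loss of infections and absence of bigeodesics).** *Let $V$ be $\mathbb Z^d$ or Poisson, with $d\ge2$.*

1. *For every $\alpha>2d+1$ and $\varepsilon>0$, we have $N_R\le R^{(d-1)(1-1/(\alpha-2d))+\varepsilon}$ with probability tending to one.*
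2. *If $2d+1<\alpha<2d+2$, or if Assumption 1.1 holds, then almost surely there is no bigeodesic.*

### 1.3. Overview of the proof

We describe the ideas informally. An edge of length $\ell$ is of use only if its time is at most of order $\ell$. Such edges have density $\ell^{-\beta}$.

**Forced edges.** A geodesic with no edge longer than $\ell$ is a geodesic for $T_\ell$. A large ball contains only polynomially many of those, and they are independent of the longer edges. If such a geodesic is long enough, some longer edge therefore shortcuts it. Edges that start and end next to the geodesic show that length $\ell^{1+b}$ is enough. Different infections cannot share an edge, and this gives Theorem 1.4.

**The exact exponent.** A path of length $m$ can make a sideways detour of size $\sqrt{m\ell}$ at cost $\ell$. By (1.1), the region it can explore in this way contains a useful edge of length $\ell$ once $m=\ell^{1/\chi}$. To exploit this, we must know that $T_\ell$ is a multiple of the Euclidean distance up to errors of order $\ell$ at such distances. We prove this by a bootstrap. Small errors make geodesics straight, straight paths meet few long edges, and a geodesic with few long edges has an even better concentrated time.

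**The variant.** An advantage $s=\lambda-1$ beats the fluctuations at the distance $n$ where $sn=n^\chi$. The density of neutral infections that reach this distance is $n^{-(d-1)\xi}=s^\zeta$. The difficulty is to show that the advantage does not help earlier, on an event of polynomially small probability. We shorten a bounded number of edges on the variant's line of descent, so that a neutral geodesic is forced through all of them. We then show that this operation is nearly injective.

### 1.4. Related literature and main contribution

For nearest-neighbour competition, Häggström and Pemantle [14] proved that two infections of equal intensity can coexist in the plane. Garet and Marchand [12] and Hoffman [17] extended this to all dimensions, and Hoffman [18] to four infections in the plane. Amir, Elboim and Kozma [3] recently ruled out coexistence for unequal intensities when $d=2$. Deijfen and Häggström [10] showed that a single variant in an infected hyperplane can survive if and only if $\lambda>1$. Theorem 1.3 gives the critical exponent of this phase transition in the long-range model.

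Counting surviving lines of descent is a form of the highways-and-byways problem of Hammersley and Welsh [16]. In the plane, Ahlberg, Hanson and Hoffman [1] proved a sublinear bound. Dembin, Elboim and Peled [11] proved a polynomial bound under a condition on the limit shape. The absence of bigeodesics in planar nearest-neighbour FPP is the subject of the recent preprint [23]. In general dimension, Alexander [2] obtained coalescence exponents and the absence of bigeodesics under unproved hypotheses on curvature and fluctuations. Exact coalescence exponents are known in solvable directed models [4]. Our results use no planarity, solvability or unproved hypothesis.

The values of $\chi$ and $\xi$ are those predicted by Zhang [25] and Krug [20] for growth with power-law noise; see also [7]. For long-range FPP with $d=1$, Chatterjee and Dey [9] recently proved stable and Gaussian limit theorems.

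Several of our tools are borrowed. Lemmas 2.2 and 2.3 are greedy-path estimates in the spirit of Gouéré and Marchand [13]. Counting points along a path of small excess length is the idea behind the entropy-controlled last-passage percolation of Berger and Torri [6]. Deducing approximate additivity and straightness from concentration and rotation invariance goes back to Newman [22] and Howard and Newman [19]. Basu, Sidoravicius and Sly [5] developed a different multi-scale argument for concentration in rotation-invariant FPP.

### 1.5. Discussion

**Example 1.5.** For $d=2$ and $\alpha=6$, the number of coexisting infections is $R^{1/5+o(1)}$, and $U(\lambda)=(\lambda-1)^{2+o(1)}$. For $d=3$ and $\alpha=8$ the exponents are $1/3$ and $5$. As $\alpha\downarrow2d+1$ we have $\theta\to0$ and $\zeta\to\infty$. So within this regime, longer-range transmission reduces diversity and makes a small advantage much less likely to prevail.

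Theorems 1.2 and 1.3 use rotation invariance, and we do not prove them on the lattice. We expect the following.

**Conjecture 1.6.** *Theorems 1.2 and 1.3 also hold for $V=\mathbb Z^d$. For $d=2$ the formulas remain valid up to $\alpha=8$, where $\theta=1/3$ and $\zeta=1$, and the exponents are constant beyond that point.*

**Organisation of the paper.** Section 2 collects preliminary estimates, and Section 3 carries out the bootstrap. In Section 4 we show that geodesics use long edges and prove Theorem 1.4. Section 5 contains the lower bounds and completes Theorem 1.2. Section 6 completes Theorem 1.3.

## 2. Preliminary results

In this section $V$ is either population. We call an edge *fast* if $|e|\ge3$ and $\tau_e\le|e|(\log|e|)^{\alpha+4}$. Since $\mathbb P(\tau_e\le t\mid V)\le t\langle e\rangle^{-\alpha}$, for $A\subset\mathbb R^d$ we have
$$\mathbb E\,\#\{\text{fast edges longer than $\ell$ with an endpoint in }A\}\le \ell^{-\beta+o(1)}\,\mathbb E|V\cap A|\qquad(\ell\to\infty).\tag{2.1}$$

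**Lemma 2.1.** *The following hold w.o.p.*

1. *Each unit cube meeting $B_n$ contains at most $\log^2n$ vertices, and each point of $B_n$ is within distance $\log n$ of a vertex.*
2. *$T_\ell(x,y)\le(1+|x-y|)(\log n)^{\alpha+3}$ for all $x,y\in B_n$ and $\ell\ge3\log n$.*
3. *If $\ell$ is a scale, then every edge $e=\{x,y\}$ with $x\in B_n$, $|e|>\ell$ and $\tau_e\le2T_{|e|}(x,y)+|e|$ is fast.*

*Proof.* Part 1 follows from Poisson tail bounds, as $d\ge2$. W.o.p. every edge in $B_{2n}$ of length at most $3\log n$ has time at most $(3\log n)^\alpha\log^2n$. Following the segment $[x,y]$ with such edges gives part 2. Part 2 holds w.o.p. simultaneously with $2^in$ in place of $n$, for all $i\ge0$. Taking $2^in$ comparable to $n+|e|$ gives part 3, because $\log(n+|e|)\le C\log|e|$. ∎

Whenever we condition on $V$, we assume that part 1 holds.

**Lemma 2.2.** *Fix $\varepsilon>0$ and condition on $V$. Let $\mathcal E$ be a set of edges in $B_n$, where membership of $e$ is determined by $\tau_e$. Suppose that each vertex has expected degree at most $\rho$ in $\mathcal E$. Let $w\ge0$ be a $3$-Lipschitz function on $\mathbb R^d$ with $\rho\int e^{-w}\le n^{-\varepsilon}$. Then w.o.p., for every vertex $x_0\in B_n$, all distinct $e_1,\dots,e_k\in\mathcal E$ and all endpoints $x_i\in e_i$,*
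$$k\le\sum_{i=1}^kw(x_i-x_{i-1})+\log^2n .$$

*Proof.* Sum $\exp(k-\sum_i w(x_i-x_{i-1}))$ over all choices. By independence, the expectation is at most $n^{d+1}\sum_{k\ge0}(C\rho\log^2n\int e^{-w})^k\le2n^{d+1}$. Now apply Markov's inequality. ∎

**Lemma 2.3.** *Let $\ell$ and $r$ be scales.*

1. *All paths $\pi$ in $B_n$ with edges of length at most $\ell$ satisfy $\sum_{e\in\pi}\langle e\rangle\prec\tau(\pi)+\ell$.*
2. *For every vertex $v\in B_n$, the number of vertices joined to $v$ by a path in $B_n$ of time at most $r$ is $O_\prec(r^d)$.*

*Proof.* 1. Edges with $\tau_e>n^{-\varepsilon}\langle e\rangle$ contribute at most $n^\varepsilon\tau(\pi)$. Let $\mathcal E_j$ consist of the remaining edges with $2^j\le\langle e\rangle<2^{j+1}$. Its expected degrees are $O_\prec(n^{-\varepsilon}2^{-j\beta})$. Since $\beta>d$, Lemma 2.2 applies with $w(z)=n^{-\varepsilon/2d}2^{-j}|z|$. So the edges of $\mathcal E_j$ on $\pi$ contribute at most
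$$2n^{-\varepsilon/2d}\sum_{e\in\pi}\langle e\rangle+2^{j+1}\log^2n.$$
Sum over $2^j\le\ell$ and rearrange.

2\. Call an edge a *bridge* if $|e|>r$ and $\tau_e\le r$. Bridges have expected degrees $O_\prec(r^{-\beta})$. By part 1, a path of time at most $r$ without bridges has length at most $n^\varepsilon r$. Suppose the paths in question use at least $k$ bridges in total. Then $k$ bridges can be ordered so that each has an endpoint within $n^\varepsilon r$ of $v$ or of an endpoint of an earlier one. The probability that such bridges exist for some $v$ is at most
$$n^{d+1}\prod_{i\le k}\big(2i\,n^{(d+1)\varepsilon}r^{-b}\big).$$
For small $\varepsilon$ and any $A$, this is $O(n^{-A})$ once $k$ is a large constant. Otherwise the vertices reached lie in $2k+1$ balls of radius $n^\varepsilon r$. ∎

We often apply part 1 to a path up to its first exit from a larger ball. This shows that a path from $B_n$ whose time and edge lengths are at most $n^{1+o(1)}$ stays in $B_{n^{1+\varepsilon}}$ w.o.p.

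## 3. Passage times without long edges

Assumption 1.1 is in force in this section. The aim is the following estimate.

**Proposition 3.1.** *For every scale $\ell$ there is a deterministic $\mu=\mu(\ell,n)=n^{o(1)}$ such that, for all $x,y\in B_n$,*
$$T_\ell(x,y)-\mu|x-y|\ \prec\ \ell\,\Big(1+\frac{|x-y|}{\ell^{1/\chi}}\Big)^{1/2}.$$

For $a\ge0$, let $\mathrm P(a)$ be this statement with an extra factor $n^a$ on the right. Lemma 2.1 gives $\mathrm P(1)$, with $\mu=1$. We show that $\mathrm P(a)$ implies $\mathrm P(2a/3)$.

### 3.1. Counting long edges on nearly optimal paths

Call a path from $x$ to $y$ *$(L,\ell)$-tight* if its edges have length at most $L$ and its time is at most $T_L(x,y)+\ell$. Sub-paths of such a path are again $(L,\ell)$-tight.

**Lemma 3.2.** *Assume $\mathrm P(a)$. Let $\ell\le L$ be scales, $G\in[1,n]$ and $\vartheta\in[1/n,1]$. Consider an $(L,\ell)$-tight path in $B_n$ of Euclidean length $D$. Let $k$ be the number of its edges longer than $\ell$, let $S$ be their total length, and let $k_\vartheta$ be the number of them with $\tau_e\le\vartheta\ell$. Then*
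$$k\prec1+\frac S{G\ell}+n^aG\,\frac D{\ell^{1/\chi}},\qquad k_\vartheta\prec1+\frac S{G\ell}+\Big(\frac1G+n^aG\,\vartheta^{\frac2{d+1}}\Big)\frac D{\ell^{1/\chi}} .$$

*Proof.* Let the path run from $x$ to $y$. Deleting the $k$ long edges leaves $k+1$ pieces, with displacements $z_i$. Their total time is at most $T_L(x,y)+\ell\le T_\ell(x,y)+\ell$. Apply $\mathrm P(a)$ to each piece and to $T_\ell(x,y)$, and use $k\ell\le S$. This gives
$$X:=\sum_i|z_i|+S-|x-y|\ \prec\ n^a\Big(S+\ell+\ell\,\frac{D}{\ell^{1/\chi}}\Big).\tag{3.1}$$

Let $u=(y-x)/|y-x|$, and set
$$w(z)=\frac{|z|-u\cdot z}{\sigma}+\frac{|z|}m,\qquad \sigma=n^aG\ell,\qquad m=\frac{\ell^{1/\chi}}{n^{a+\varepsilon}\,G\,\vartheta^{2/(d+1)}} .$$
Polar coordinates give $\int e^{-w}\le C\sigma^{(d-1)/2}m^{(d+1)/2}$. By (1.1), this is at most $Cn^{-3\varepsilon/2}\vartheta^{-1}\ell^\beta$. The edges with $|e|>\ell$ and $\tau_e\le\vartheta\ell$ have expected degrees $O_\prec(\vartheta\ell^{-\beta})$. So if $m\ge1$, Lemma 2.2 applies, simultaneously for the polynomially many pairs of vertices $x,y$.

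Take $x_0=x$, and let $x_1,x_2,\dots$ be the starting points of these edges in their order along the path. The polygon through $x_0,x_1,\dots,y$ has length at most $\min\{D,|x-y|+X\}$. Hence
$$k_\vartheta\le X/\sigma+D/m+\log^2n .$$
This is trivially true if $m<1$. Together with (3.1), it proves the second bound, as $\varepsilon$ is arbitrary.

By tightness and Lemma 2.1(3), all $k$ long edges are fast. Fast edges longer than $\ell$ have expected degrees $O_\prec(\ell^{-\beta})$, so the same argument with $\vartheta=1$ proves the first bound. ∎

### 3.2. Proof of Proposition 3.1

Assume $\mathrm P(a)$ and fix a scale $L$. We use Lemma 3.2 with $n^{4/3}$ in place of $n$, so that it covers all $T_L$-geodesics between points of $B_{10n}$. Put
$$\Delta(r)=n^{2a/3}L\,(1+r/L^{1/\chi})^{1/2}.$$

**Step 1: the sum of squares.** Fix $x,y\in B_{10n}$ at distance $r$. Let $\gamma$ be their $T_L$-geodesic and $W=\sum_{e\in\gamma}\langle e\rangle^2$. We claim that
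$$W\prec\Delta(r)^2.\tag{3.2}$$
Lemmas 2.1 and 2.3 give $\sum_{e\in\gamma}\langle e\rangle\prec r+L$. So edges of length at most $2n^\varepsilon$ contribute $O_\prec(n^\varepsilon(r+L))$ to $W$.

For $\ell=2^{-i}L\ge n^\varepsilon$, let $k_\ell$ and $S_\ell$ be the number and total length of the edges of $\gamma$ longer than $\ell$. The remaining edges contribute at most $4\sum_\ell\ell^2k_\ell$ to $W$, while $\sum_\ell\ell S_\ell\le2W$. Apply Lemma 3.2 with $G=n^\varepsilon$. Since $\chi\ge1/2$, we have $1\le\ell^{2-1/\chi}\le L^{2-1/\chi}$, and therefore
$$W\prec n^{-\varepsilon}W+L^2+n^{4a/3+\varepsilon}L^{2-1/\chi}(r+L).$$
The first term on the right is absorbed, and (3.2) follows.

**Step 2: concentration.** We use the following form of Talagrand's convex distance inequality [24, Theorem 4.1.1]. Let $A,A'$ be events in a product space. Suppose each $\omega\in A$ has weights $c_Q\ge0$ such that $\sum_Q c_Q^2\le v$, and $\sum_{Q:\,\omega_Q\ne\omega'_Q}c_Q\ge t$ for all $\omega'\in A'$. Then $\mathbb P(A)\mathbb P(A')\le e^{-t^2/4v}$.

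Discard all unit cubes that miss $B_{n^2}$, which w.o.p. does not change $T_L(x,y)$. Order the remaining cubes. Let $\omega_Q$ list the vertices in $Q$, together with a unit exponential variable for every pair consisting of a label in $Q$ and a label in a cube $Q'\ge Q$. These independent coordinates determine the edge times.

Let $\mathcal G$ be the event that Lemma 2.1(1) and (2) hold with $n^{3/2}$ in place of $n$, that $\gamma\subset B_{n^{4/3}}$, and that $W\le n^\varepsilon\Delta(r)^2$. It holds w.o.p.

Take $\omega,\omega'\in\mathcal G$ and follow $\gamma(\omega)$ in the configuration $\omega'$. An edge $e$ is unchanged if the two configurations agree on the cubes of its endpoints. Otherwise it can be replaced by a path of time at most $n^\varepsilon\langle e\rangle$ between the $\omega'$-vertices nearest to its endpoints. Hence
$$T_L(x,y)(\omega')\le T_L(x,y)(\omega)+n^\varepsilon+\sum_{Q:\,\omega_Q\neq\omega'_Q}c_Q,\qquad c_Q=n^\varepsilon\sum_{e\in\gamma(\omega),\ e\cap Q\ne\emptyset}\langle e\rangle .$$
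Each cube holds $O(\log^2n)$ vertices, so $\sum_Q c_Q^2\le n^{4\varepsilon}\Delta(r)^2$.

By invariance under translations and rotations, the median of $T_L(x,y)$ is a function $g(r)$. Talagrand's inequality, applied on both sides of the median, gives
$$T_L(x,y)-g(|x-y|)\prec\Delta(|x-y|).\tag{3.3}$$
With Lemma 2.1(2), this implies
$$g(r)-g(r')\prec|r-r'|+\Delta(\max\{r,r'\}).\tag{3.4}$$
A union bound over integer points now shows that (3.3) holds for all $x,y\in B_{9n}$ simultaneously.

**Step 3: the median is almost linear.** For $r+r'\le2n$ we claim that
$$g(r+r')-g(r)-g(r')\prec\Delta(r+r').\tag{3.5}$$
The upper bound follows from the triangle inequality and (3.3). For the lower bound we may assume $r,r'>2L$, by (3.4).

Consider the $T_L$-geodesic from $0$ to $y=(r+r')\mathbf e$. Let $v$ be its last vertex before it first leaves $B_r$. Let $v'$ be its first vertex after its last visit to the complement of $y+B_{r'}$. Then $v$ precedes $v'$, so $T_L(0,y)\ge T_L(0,v)+T_L(v',y)$. Moreover $|v|\in[r-L,r]$ and $|y-v'|\in[r'-L,r']$. So (3.3) and (3.4) give the lower bound.

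Set $\mu=g(2n)/2n$. Lemmas 2.1 and 2.3 show that $\mu=n^{o(1)}$. For $r_j=2^{1-j}n\ge 1$, iterating (3.5) gives
$$g(r_j)-\mu r_j\prec\sum_{i\le j}2^{i-j}\Delta(r_i)\le C\Delta(r_j),$$
because $\Delta(2r)\le\sqrt2\,\Delta(r)$. Any $r\le2n$ is, up to a bounded error, a sum of $O(\log n)$ such numbers. So (3.5) yields $g(r)-\mu r\prec\Delta(r)$.

Together with (3.3), this is $\mathrm P(2a/3)$, with a constant $\mu$ that does not depend on $a$. Iterating gives $\mathrm P(a)$ for every $a>0$, which is the proposition. ∎

## 4. Geodesics use long edges

**Proposition 4.1.** *Let $\nu=1+b$, for either population. Under Assumption 1.1 one may instead take $\nu=1/\chi$. Let $\ell$ be a scale and $\varepsilon>0$. Then w.o.p. all vertices $x,y\in B_n$ with $|x-y|\ge n^\varepsilon\ell^\nu$ satisfy*
$$T(x,y)\le T_\ell(x,y)-\ell .$$

*Proof.* Put $\eta=\varepsilon/(2\alpha+2)$ and $\sigma=n^\eta\ell$. Let $m=\sigma$ in the first case and $m=\ell^{1/\chi}$ in the second. We may assume that $\varepsilon$ is small, so that $\sigma=o(m)$ in the second case.

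Condition on $V$ and on the times of all edges of length at most $\ell$. This determines $T_\ell$, and we may assume that the estimates of Sections 2 and 3 for $T_\ell$ hold in $B_{n^2}$. The longer edges are still independent, with their original laws.

Fix $x,y$ and consider their $T_\ell$-geodesic. For $0\le i\le|x-y|/20m$, let $v_i$ be its first vertex at distance at least $10im$ from $x$. Let $v_i'$ be the first later vertex at distance at least $m$ from $v_i$. Then $m\le|v_i-v_i'|\le m+\ell$. We define a set $\mathcal S_i$ of edges $\{z,z'\}$, each of length comparable to $\sigma$, such that
$$T_\ell(v_i,z)+\ell+T_\ell(z',v_i')\le T_\ell(v_i,v_i')-\ell .\tag{4.1}$$

*First case.* Take $z$ within distance $\ell$ of $v_i$, and $z'$ within distance $\ell$ of $v_i'$. The left side of (4.1) is $O_\prec(\ell)$ by Lemma 2.1. By Lemma 2.3, $T_\ell(v_i,v_i')\ge n^{\eta/2}\ell$. So (4.1) holds, and $|\mathcal S_i|\ge n^{-o(1)}\ell^{2d}$.

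*Second case.* Let $u$ be the direction of $v_i'-v_i$. Take $z$ in the cylinder of radius $\sqrt{m\ell}$ with axis $v_i+[m/4,m/2]u$, and $z'$ within distance $\ell$ of $z+\sigma u$. Then
$$|v_i-z|+|z'-v_i'|\le|v_i-v_i'|-\sigma+C\ell.$$
By Proposition 3.1, the left side of (4.1) is at most $T_\ell(v_i,v_i')-\mu\sigma+O_\prec(\ell)$. So (4.1) holds. By (1.1), $|\mathcal S_i|\ge n^{-o(1)}\ell^{\beta+d}=n^{-o(1)}\ell^{\alpha-1}$.

The sets $\mathcal S_i$ are disjoint. If one of their edges has time at most $\ell$, then (4.1) gives the conclusion for $x,y$. In both cases, the probability that none does is at most
$$\exp\Big(-c\,\ell\sigma^{-\alpha}\sum_i|\mathcal S_i|\Big)\le\exp\big(-n^{\varepsilon-(\alpha+1)\eta-o(1)}\big).$$
A union bound over $x,y$ finishes the proof. ∎

*Proof of Theorem 1.4 and of the upper bound in Theorem 1.2.* Let $\nu$ be as in Proposition 4.1, and set $n=3R$, $\ell=R^{1/\nu-\varepsilon}$ and $\theta_\nu=d-\beta/\nu$. Note that
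$$\theta_{1+b}=(d-1)\frac{b}{1+b},\qquad\theta_{1/\chi}=\theta .$$
Let $Y$ be the number of fast edges longer than $\ell$ with an endpoint in $B_{3R}$. By (2.1), $Y\le R^{\theta_\nu+(\beta+1)\varepsilon}$ with probability tending to one.

Consider a geodesic that starts in $B_R$ and leaves $B_{3R}$. By Proposition 4.1, w.o.p. it uses an edge longer than $\ell$ no later than at its first exit. By Lemma 2.1(3), this edge is fast.

Each surviving infection travels along such a geodesic, and the geodesics of different infections are vertex-disjoint. Hence $N_R\le Y$ w.o.p. This proves Theorem 1.4(1) and the upper bound in Theorem 1.2.

Now let $v\in B_R$ lie on a bigeodesic. Follow it in both directions up to the first edge longer than $\ell$. This shows that $v$ lies on the $T_\ell$-geodesic between two vertices of $B_{3R}$, each of which is an endpoint of an edge counted by $Y$. By Lemmas 2.1 and 2.3, such a geodesic has $O_\prec(R)$ vertices. So, with probability tending to one, at most $R^{2\theta_\nu+1+C\varepsilon}$ vertices of $B_R$ lie on bigeodesics.

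We have $\theta_\nu<(d-1)/2$ if $\nu=1+b$ and $b<1$, and also if $\nu=1/\chi$. For small $\varepsilon$, the count is then $o(R^d)$. The vertices on bigeodesics form a stationary point process. By the ergodic theorem its intensity is zero, so it is almost surely empty. ∎

## 5. Lower bounds

Assumption 1.1 is in force from now on. By the *axis* we mean the line $\mathbb R\mathbf e$.

### 5.1. Geodesics near the axis

Let $H$ be either $\mathbb H$ or $B_R$, and let $\bar z$ be the point of $H$ nearest to $z$. If $H=B_R$, we take $r\ge R$ and work on the event that Lemma 2.1(1) holds with $n=R$.

**Lemma 5.1.** *Let $\varepsilon>0$ be small and $r$ large. Outside an event of probability at most $r^{-\varepsilon}$, the following holds for every vertex $z\in B_{5r}\setminus H$ within distance $2r^{\xi+\varepsilon}$ of the axis. The geodesic from $H$ to $z$ has no edge longer than $16r^{\chi+\varepsilon}$. It starts within distance $r^{\xi+2\varepsilon/3}$ of $\bar z$, and stays within that distance of the segment $[\bar z,z]$.*

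*Proof.* Take $n=50r$ and $h_0=r^{\xi+\varepsilon}$. For $h=2^ih_0\le40r$, put $\ell(h)=h^2r^{-1-\varepsilon}$. Consider the fast edges longer than $\ell(h)$ that have an endpoint in $B_{20r}$ within distance $h$ of the axis. By (2.1) and (1.1), their expected number is at most
$$rh^{d-1}\ell(h)^{-\beta+o(1)}\le r^{-(1+b)\varepsilon+o(1)}.$$
We may thus assume that there are none, for every $h$. Since $\ell(h)\ge r^\chi$, the error in Proposition 3.1 for $T_{\ell(h)}$ is $O_\prec(\ell(h))$. Starting from a vertex of $H$ near $\bar z$, we get for every $h$ that
$$T(H,z)\le\mu|z-\bar z|+O_\prec(\ell(h)),\qquad\mu=\mu(\ell(h),n).\tag{5.1}$$

Follow the geodesic backwards from $z$, and first take the largest $h$. Up to its exit from $B_{20r}$, the geodesic has no edge longer than $\ell(h)$, by Lemma 2.1(3). An exit would thus take time at least $14\mu r$, contrary to (5.1). So the geodesic stays in $B_{20r}$.

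Now let $h$ be the smallest value for which the geodesic stays within distance $h$ of the axis. Its edges have length at most $\ell(h)$. Let $x\in H$ be its starting point and $v$ any of its vertices. Proposition 3.1 and (5.1) give
$$|x-v|+|v-z|\le|z-\bar z|+O_\prec(\ell(h)).$$
Convexity of $H$ gives $|x-z|^2\ge|x-\bar z|^2+|z-\bar z|^2$. Hence both $|x-\bar z|$ and the distance from $v$ to $[\bar z,z]$ are $O_\prec(\sqrt{r\ell(h)})=O_\prec(hr^{-\varepsilon/2})$. The segment lies within $2h_0$ of the axis, so minimality forces $h\le4h_0$. The claims follow. ∎

### 5.2. Proof of Theorem 1.2

Only the lower bound remains. Let $r_j=2^jR$ and $h_j=r_j^{\xi+\varepsilon}$, where $\xi+\varepsilon<1$. With probability $1-o(1)$, Lemma 5.1 holds for $H=B_R$ and all $r_j$.

Fix $J$, and let $z_{J+1}$ be the vertex nearest to $\frac92r_J\mathbf e$. Consider the geodesic from $B_R$ to $z_{J+1}$. For $j\le J$, let $z_j$ be its first vertex outside $B_{2r_j}$. We show by downward induction that $|z_j|\le\frac52r_j$ and that $z_j$ is within $h_j$ of the positive half-axis.

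Suppose this holds for $z_{j+1}$. Lemma 5.1 with $r=r_j$ shows that $|z_j|=(2+o(1))r_j$, and that $z_j$ is within $o(h_j)$ of $[0,z_{j+1}]$. As $|z_{j+1}|\ge4r_j$, the distance from $z_j$ to the positive half-axis is at most
$$(\tfrac12+o(1))h_{j+1}=(2^{\xi+\varepsilon-1}+o(1))h_j\le h_j.$$
This completes the induction. A last application of Lemma 5.1, to $z_1$, shows that the geodesic starts within $h_0$ of $R\mathbf e$.

This holds for every $J$, and there are finitely many possible starting vertices. So with probability $1-o(1)$, an infection that starts within $R^{\xi+\varepsilon}$ of $R\mathbf e$ survives. By rotation invariance, the same is true at each point of $\partial B_R$.

Choose $cR^{(d-1)(1-\xi-\varepsilon)}$ points of $\partial B_R$ at mutual distances larger than $2R^{\xi+\varepsilon}$. By Markov's inequality, with probability tending to one at least half of them have a surviving infection nearby. These infections are distinct, and $\varepsilon$ is arbitrary. ∎

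### 5.3. The lower bound in Theorem 1.3

The infection $\ominus$ cannot reach a vertex $v$ before time $T(\mathbb H,v)$. So $x$ is successful if there is a walk from $x$, with infinitely many distinct vertices, that reaches each later vertex $v$ in $\tau$-time less than $\lambda T(\mathbb H,v)$.

Let $s=\lambda-1$, and define $r$ by $s=r^{\chi-1+5\varepsilon}$. Put $r_j=2^jr$ and $\ell_j=16r_j^{\chi+\varepsilon}$, and let $z_j$ be the vertex nearest to $r_j\mathbf e$. With probability $1-o(1)$, for all $j$, Lemma 5.1 holds for $H=\mathbb H$ and $r_j$, and Proposition 3.1 holds for $\ell_j$ and $n=50r_j$. Write $\mu_j$ for the constant in the latter. Then
$$T(\mathbb H,v)=\mu_j\,v\cdot\mathbf e+O(r_j^{\chi+2\varepsilon})\tag{5.2}$$
for all vertices $v\in B_{5r_j}\setminus\mathbb H$ within $2r_j^{\xi+\varepsilon}$ of the axis.

Let $v$ lie on the $T_{\ell_j}$-geodesic $\gamma_j$ from $z_j$ to $z_{j+1}$. Proposition 3.1 gives $|v-z_j|+|v-z_{j+1}|\le r_j+O_\prec(\ell_j)$. So (5.2) applies to $v$, and $|v-z_j|\le v\cdot\mathbf e-r_j+O_\prec(\ell_j)$. It follows that
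$$T_{\ell_j}(z_j,v)\le T(\mathbb H,v)-T(\mathbb H,z_j)+O(r_j^{\chi+2\varepsilon}).$$

Concatenate the geodesic from $\mathbb H$ to $z_0$ with $\gamma_0,\gamma_1,\dots$. This walk reaches $v\in\gamma_j$ by time $T(\mathbb H,v)+Cr_j^{\chi+2\varepsilon}$. On the other hand,
$$sT(\mathbb H,v)\ge sr_j^{1-\varepsilon}\ge r_j^{\chi+4\varepsilon}.$$
So the starting vertex of the walk is successful. By Lemma 5.1, it lies within $r^{\xi+\varepsilon}$ of the origin. Therefore $U(\lambda)\ge cr^{-(d-1)(\xi+\varepsilon)}$. Letting $\varepsilon\downarrow0$ gives $U(\lambda)\ge s^{\zeta+o(1)}$. ∎

## 6. Upper bound on the survival of a variant

We now estimate a polynomially small quantity, so the exceptional event of Lemma 5.1 is too likely to be discarded. The next lemma replaces it.

### 6.1. Edges that can be shortened

**Lemma 6.1.** *Fix $\delta>0$, and let $\varepsilon>0$ be small in terms of $\delta$. Let $n^\delta\le r\le n$ and $\ell=r^\chi n^{-\varepsilon}\le L\le n$. W.o.p., every $(L,\ell)$-tight path $\pi$ in $B_{n^2}$ with $\tau(\pi)\le2r$ has the following properties.*

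1. *At most $n^{6\varepsilon}$ of its edges are longer than $\ell$.*
2. *If its endpoints $x,y$ satisfy $r/2\le\tau(\pi)<T(x,y)+\ell$, then it has an edge with $|e|>\ell$ and $\tau_e>r^\chi n^{-(5d+6)\varepsilon}$.*

*Proof.* By Proposition 3.1, Lemma 3.2 holds with $a=0$, also in $B_{n^2}$. Put $L_1=r^\chi n^\varepsilon$. We first show that $\pi$ has $O_\prec(1)$ edges longer than $L_1$.

Fix a small $\eta>0$. Consider a sub-path whose edges have length at most $L'\in(L_1,L]$. Its Euclidean length is $O_\prec(r+L')$. Let $k$ be the number of its edges longer than $L''=\max\{L'n^{-\eta},L_1\}$. Lemma 3.2 with $G=n^{2\eta}$ gives
$$k\prec1+n^{-\eta}k+n^{2\eta}\frac{r+L'}{(L'')^{1/\chi}} .$$
The last term is bounded if $\eta$ is small, so $k\prec1$. Start with $L'=L$, cut at these edges, and repeat with $L''$ in place of $L'$. After at most $\lceil 1/\eta\rceil$ rounds, we have removed $O_\prec(1)$ edges. What remains is $O_\prec(1)$ *pieces*, whose edges have length at most $\min\{L,L_1\}$.

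Each piece has Euclidean length $D\prec r$, so $D/\ell^{1/\chi}\prec n^{2\varepsilon}$. Lemma 3.2 with $G=n^{3\varepsilon}$ shows that it has $O_\prec(n^{5\varepsilon})$ edges longer than $\ell$. This proves part 1. It also shows that $S/\ell\prec n^{7\varepsilon}$ for each piece.

Suppose that part 2 fails. Then all edges longer than $\ell$ have $\tau_e\le\vartheta\ell$, where $\vartheta=n^{-5(d+1)\varepsilon}$. The second bound of Lemma 3.2, with $G=n^{7\varepsilon}$, shows that each piece has $O_\prec(1)$ edges longer than $\ell$.

The removed edges have total time $O_\prec(\ell)$, so some piece has time at least $rn^{-o(1)}$. By tightness and Lemma 2.1, its endpoints are at least $rn^{-o(1)}$ apart. It therefore contains $n^{\varepsilon/2}$ edge-disjoint sub-paths whose endpoints are at distance at least $rn^{-3\varepsilon/4}\ge n^{\varepsilon/4}\ell^{1/\chi}$.

The time of each such sub-path exceeds the passage time between its endpoints by less than $\ell$. By Proposition 4.1, each contains an edge longer than $\ell$. This is a contradiction. ∎

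### 6.2. Proof of Theorem 1.3

Fix a small $\kappa>0$, an integer $J\ge4/\kappa$, and then $\varepsilon>0$ small in terms of $J$. Define $n$ by $s=\lambda-1=n^{\chi-1-\kappa}$. For $1\le j\le J$, put
$$r_j=n^{j/J},\qquad\ell_j=r_j^\chi n^{-\varepsilon},\qquad\delta_j=r_j^\chi n^{-(5d+6)\varepsilon},$$
and let $L=\ell_J$. Since $sr_j\le n^{-\kappa}r_j^\chi$, we have
$$sr_j<\ell_j\quad(j\le J),\qquad sr_{j+1}<\delta_j\quad(j<J).\tag{6.1}$$

**Step 1: marking the line of descent.** Let $x\in B_n$ be successful, and let $t_v$ be the infection time of $v$ in the corresponding process. Both infections have intensity at least $1$, so
$$t_v\le T(\mathbb H,v),\qquad t_{v'}\le t_v+T(v,v').\tag{6.2}$$
Let $\pi$ be the path along which $\oplus$ travels from $x$ to some vertex infected after time $n$. Its sub-path from $v$ to $v'$ has $\tau$-time $\lambda(t_{v'}-t_v)$. By (6.2), this is at most $2T(v,v')$, and at most $T(v,v')+st_{v'}$.

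Let $e_j$ be the first edge of $\pi$ such that either $|e_j|>L$, or both $|e_j|>\ell_j$ and $\tau_{e_j}>\delta_j$. We claim that, w.o.p. for all such $x$, the edge $e_j$ exists and its starting vertex $v_j$ has $t_{v_j}\le r_j$.

Let $\pi'$ be the part of $\pi$ infected by time $r_j$, and let $f$ be the next edge. We may suppose that none of these edges is longer than $L$, so that they lie in $B_{n^{1+\varepsilon}}$. If $\tau_f\ge r_j/2$, then $|f|>\ell_j$ by Lemma 2.1, and $f$ qualifies. Otherwise $r_j/2\le\tau(\pi')\le2r_j$, and Lemma 6.1(2) applies to $\pi'$ by (6.1). This proves the claim.

The edges $e_1,\dots,e_J$ occur in this order along $\pi$, though some may coincide. The edge $e_J$ is the first one longer than $L$. It starts in $B_{n^{1+\varepsilon}}$ and is fast, by Lemma 2.1(3).

**Step 2: shortening the marked edges.** Let $f_1,\dots,f_p=e_J$ be the distinct marked edges, with starting vertices $u_1,\dots,u_p$. For $i<p$, let $j(i)$ be the largest index with $e_{j(i)}=f_i$, and subtract $\delta_i'=\delta_{j(i)}$ from $\tau_{f_i}$. The new times are positive. We write $T'$ for the new passage times.

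Let $\Gamma_i$ be the $T'_L$-geodesic from $\mathbb H$ to $u_{i+1}$. We claim that it contains $f_i$. Following $\pi$ gives
$$T'_L(\mathbb H,u_{i+1})\le\lambda t_{u_{i+1}}-\sum_{h\le i}\delta_h'.$$
Suppose that $\Gamma_i$ avoids $f_i$. Let $z$ be its first vertex that lies on $\pi$ at or after $u_{i+1}$. Before $z$, the only shortened edges it can use are $f_1,\dots,f_{i-1}$. So by (6.2),
$$T'_L(\mathbb H,u_{i+1})\ge T(\mathbb H,z)-\sum_{h<i}\delta_h'\ge t_{u_{i+1}}-\sum_{h<i}\delta_h' .$$
Together these give $\delta_{j(i)}\le st_{u_{i+1}}\le sr_{j(i)+1}$, contrary to (6.1).

So $\Gamma_i$ contains $f_i$, hence $u_i$, and hence $\Gamma_{i-1}$. By induction, the new configuration belongs to the event $\mathcal A(x,e_1,\dots,e_J)$ defined by the following conditions.

* **(a)** The edge $e_J$ is fast and longer than $L$, and $v_J\in B_{n^{1+\varepsilon}}$.
* **(b)** Each $e_j\ne e_J$ is longer than $\ell_j$ and lies on the $T_L$-geodesic from $\mathbb H$ to $v_J$.
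* **(c)** $T_L(\mathbb H,v_j)\le2r_j$ for all $j$, and $T_L(x,v_1)\le2r_1$.

**Step 3: counting.** Condition on $V$. A tuple $(x,e_1,\dots,e_J)$ of a vertex and oriented edges determines the shortening. Shortening is a translation of the edge times that does not decrease their exponential densities. So the probability that the shortened times are positive and lie in $\mathcal A(x,e_1,\dots,e_J)$ is at most the probability of that event. Writing $M$ for the number of successful vertices in $B_n$, we obtain
$$\mathbb EM\le o(1)+\mathbb E\sum_{(x,e_1,\dots,e_J)}\mathbb 1_{\mathcal A(x,e_1,\dots,e_J)} .$$
Here $x$ and the edges other than $e_J$ range over $B_{n^2}$. The number of such tuples satisfying (a) has a second moment that is polynomial in $n$. By the Cauchy–Schwarz inequality, it thus suffices to bound the sum w.o.p.

Fix $e_J$. For $j<J$, apply Lemma 6.1(1) to the initial part, of time at most $2r_j$, of the $T_L$-geodesic from $\mathbb H$ to $v_J$. By (b) and (c), this leaves at most $Cn^{6\varepsilon}$ choices for $e_j$. By (c) and Lemma 2.3(2), there are then $O_\prec(n^{d/J})$ choices for $x$. Finally, by (a) and (2.1), the expected number of choices for $e_J$ is at most $n^{d-\beta\chi+C\varepsilon}$. Hence
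$$\mathbb EM\le n^{\theta+d/J+CJ\varepsilon}.$$

It remains to consider successful vertices that project to within $n/2$ of the origin on $\partial\mathbb H$ but lie at depth $h\ge n/2$. The first edge used by such a variant has length at least $h$. By Lemma 2.1(3) with $4h$ in place of $n$, it is fast, outside an event whose probability decays faster than any power of $h$. By (2.1), the expected number of these vertices is at most
$$\sum_{h=2^in/2}n^{d-1}h^{1-\beta+o(1)}=o(1).$$

Dividing by the area $cn^{d-1}$, we conclude that
$$U(\lambda)\le Cn^{-(d-1)\xi+d/J+CJ\varepsilon},\qquad n=s^{-1/(1-\chi+\kappa)}.$$
Let $\varepsilon\downarrow0$, then $J\to\infty$, and then $\kappa\downarrow0$. This gives $U(\lambda)\le s^{\zeta+o(1)}$. Together with Section 5.3, it proves the theorem. ∎

## References

1. D. Ahlberg, J. Hanson and C. Hoffman. The number of geodesics in first-passage percolation is sublinear. arXiv:2208.11576.
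2. K. S. Alexander. Geodesics, bigeodesics, and coalescence in first passage percolation in general dimension. arXiv:2001.08736.
3. G. Amir, D. Elboim and G. Kozma. No coexistence in the two-type Richardson model when one side is stronger than the other. arXiv:2611.30382.
4. R. Basu, S. Sarkar and A. Sly. Coalescence of geodesics in exactly solvable models of last passage percolation. arXiv:1704.05219.
5. R. Basu, V. Sidoravicius and A. Sly. Rotationally invariant first passage percolation: concentration and scaling relations. arXiv:2312.14143.
6. Q. Berger and N. Torri. Entropy-controlled last-passage percolation. *Ann. Appl. Probab.* 29, 2019.
7. G. Biroli, J.-P. Bouchaud and M. Potters. Extreme value problems in random matrix theory and other disordered systems. *J. Stat. Mech.*, P07019, 2007.
8. S. Chatterjee and P. S. Dey. Multiple phase transitions in long-range first-passage percolation on square lattices. *Comm. Pure Appl. Math.* 69, 2016.
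9. S. Chatterjee and P. S. Dey. Scaling limit and universality for one-dimensional long-range first-passage metric in the linear-growth regime. arXiv:2610.37180.
10. M. Deijfen and O. Häggström. The two-type Richardson model with unbounded initial configurations. *Ann. Appl. Probab.* 17, 2007.
11. B. Dembin, D. Elboim and R. Peled. Coalescence of geodesics and the BKS midpoint problem in planar first-passage percolation. arXiv:2204.02332.
12. O. Garet and R. Marchand. Coexistence in two-type first-passage percolation models. *Ann. Appl. Probab.* 15, 2005.
13. J.-B. Gouéré and R. Marchand. Continuous first-passage percolation and continuous greedy paths model: linear growth. *Ann. Appl. Probab.* 18, 2008.
14. O. Häggström and R. Pemantle. First passage percolation and a model for competing spatial growth. *J. Appl. Probab.* 35, 1998.
15. O. Hallatschek and D. R. Nelson. Life at the front of an expanding population. *Evolution* 64, 2010.
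16. J. M. Hammersley and D. J. A. Welsh. First-passage percolation, subadditive processes, stochastic networks, and generalized renewal theory. In *Bernoulli 1713, Bayes 1763, Laplace 1813*. Springer, 1965.
17. C. Hoffman. Coexistence for Richardson type competing spatial growth models. *Ann. Appl. Probab.* 15, 2005.
18. C. Hoffman. Geodesics in first passage percolation. *Ann. Appl. Probab.* 18, 2008.
19. C. D. Howard and C. M. Newman. Geodesics and spanning trees for Euclidean first-passage percolation. *Ann. Probab.* 29, 2001.
20. J. Krug. Kinetic roughening by exceptional fluctuations. *J. Phys. I France* 1, 1991.
21. B. Lodewijks and N. Maitra. Long-range competition on the torus. arXiv preprint, 2024.
22. C. M. Newman. A surface view of first-passage percolation. In *Proceedings of the ICM, Zürich 1994*. Birkhäuser, 1995.
23. OpenAI. No bigeodesics in planar first-passage percolation. Preprint, github.com/openai/math, 2026.
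24. M. Talagrand. Concentration of measure and isoperimetric inequalities in product spaces. *Publ. Math. IHÉS* 81, 1995.
25. Y.-C. Zhang. Non-universal roughening of kinetic self-affine interfaces. *J. Phys. France* 51, 1990.
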